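\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\Sper}{\operatorname{Sper}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\rk}{\operatorname{rk}_2}
\newcommand{\rr}{\operatorname{rr}}
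\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Ze}{\operatorname{Z}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\numberwithin{equation}{section}

\begin{document}

\title[Global Semianalytic Sets]{Global Semianalytic Sets\\ and the Valuation Theory of Analytic Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a real analytic manifold of any dimension, the closure of a global semianalytic set and every union of its connected components are global semianalytic. We also bound, in terms of the dimension alone, the number of analytic functions needed to describe such a set. These results come from an intrinsic characterization of global semianalytic sets, which rests on a bound for the value groups of certain orderings of fields of meromorphic functions.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
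The real algebra of analytic \emph{germs} is well understood. Risler's Nullstellensatz and his solution of Hilbert's 17th Problem explain equations and inequalities between germs, and \L ojasiewicz~\cite{Loj} showed that closures and connected components of semianalytic sets are semianalytic. Aschenbrenner and Srhir~\cite{AS} derive the first two results, along with their complex and $p$-adic counterparts, from Weierstrass Division and quantifier elimination for valued fields.

For the ring $\cO(M)$ of \emph{all} analytic functions on a non-compact real analytic manifold $M$, Weierstrass Division is unavailable, and the ring is not noetherian. Even the geometry of the sets defined by $\cO(M)$ has been unclear. A subset of $M$ is \emph{global semianalytic} if it is a finite boolean combination of sets $\{g>0\}$ with $g\in\cO(M)$. Are closures and connected components of such sets global semianalytic? These questions go back to the 1980s. They were answered positively by Ruiz~\cite{Ruiz88,Ruiz90} under compactness assumptions, and in low dimension, notably for $\dim M=2$ by Castilla and Andradas~\cite{CA}. For the general case, which has remained open, see~\cite{ABF16,ABFbook}. The difficulty is that the singularities of a single analytic function may become arbitrarily complicated as one goes to infinity in $M$. The local arguments then call for more and more auxiliary functions.

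In this paper we answer both questions without any restriction. Valued fields again take the leading part: they serve to keep the number of auxiliary functions bounded.

\subsection*{Components and closures}
Let $M$ be a real analytic manifold and $S\subseteq M$. Say that $E\subseteq M$ is \emph{determined by the local topology of $S$} if $x\in E\Leftrightarrow x'\in E$ whenever the germs of the pair $(M,S)$ at $x$ and at $x'$ are homeomorphic. Examples are the closure, the interior and the boundary of $S$, the set of points at which $S$ has a given dimension, and the set of points at which $S$ is a topological manifold.

\begin{theoremA}
Suppose $S$ is global semianalytic. Then so is every union of connected components of $S$, and so is every set determined by the local topology of $S$.
\end{theoremA}

\noindent
The union may be infinite. Our second theorem is the global analytic counterpart of Br\"ocker's bound for semialgebraic sets.

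\begin{theoremB}
For each $n$ there is a number $b(n)$ with the following property: every global semianalytic subset of a real analytic manifold $M$ of dimension $n$ is a boolean combination of at most $b(n)$ sets $\{g>0\}$ with $g\in\cO(M)$.
\end{theoremB}

\subsection*{An intrinsic criterion}
A subset of $M$ is \emph{$C$-analytic} if it is the zero set of an element of $\cO(M)$. In the next theorem no regularity is assumed of $S$, and no inequalities appear in the condition imposed on it. We put $\dim\emptyset=-1$.

\begin{theoremC}
A set $S\subseteq M$ is global semianalytic if and only if for each non-empty $C$-analytic $X\subseteq M$, the boundary of $S\cap X$ in $X$ is contained in a $C$-analytic set of dimension less than $\dim X$.
\end{theoremC}

\noindent
The condition is global in nature. For instance, the union of the segments $\{(x,jx):j\leq x\leq j+1\}$, $j=1,2,\dots$, is described near each point of $\R^2$ by polynomials, but no non-zero element of $\cO(\R^2)$ vanishes on it.

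\subsection*{Value groups}
Let $\fq$ be a prime ideal of $\cO(\R^N)$ whose zero set $\Ze(\fq)$ is non-empty. Call an ordering of $\Frac(\cO(\R^N)/\fq)$ \emph{geometric} if any finitely many analytic functions which are positive for it are simultaneously positive at some point of $\Ze(\fq)$. The valuation-theoretic fact behind Theorems~A--C is the following. (The dimension of $\fq$ is $N$ minus its height.)

\begin{theoremD}
For each $n$ there is a number $s(n)$ such that if $\dim\fq\leq n$ and $\Gamma$ is the value group of the natural valuation of a geometric ordering of $\Frac(\cO(\R^N)/\fq)$, then $\Gamma/2\Gamma$ has at most $2^{s(n)}$ elements.
\end{theoremD}

\noindent
Here is the idea of the proofs. Near the generic points of an irreducible analytic set, and away from a thin exceptional region, the set we wish to describe depends only on finite jets. Theorem~D in lower dimension and Br\"ocker's theory of fans reduce the number of functions needed there to one depending only on the ambient dimension. Cartan's Theorem~B then interpolates these jets along infinitely many irreducible sets at once. What is left undecided lies near an analytic set of smaller dimension, and we repeat. Applied to covers obtained by adjoining square roots, the same procedure proves Theorem~D in the next dimension. The resulting bounds are very large, and we do not address their optimal values.

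\subsection*{Organization of the paper}
Section~\ref{sec:val} is algebraic and ends with a separation theorem over noetherian local rings. Section~\ref{sec:an} collects what we need about global analytic functions and introduces the neighborhoods, called horns, on which jets control signs. The gluing procedure is carried out in Section~\ref{sec:glue}. It is used in Section~\ref{sec:groups} to prove Theorem~D, and in Section~\ref{sec:comp} to treat connected components on an irreducible set. Theorems~A, B and~C are deduced in Section~\ref{sec:main}.

\subsection*{Related work}
The theory in the compact case, including bounds on the number of inequalities, is presented in \cite[Chapter~VIII]{ABR}. There, as in \cite{CA}, one relies on the Artin--Lang property, which says that all orderings are geometric and contains a solution of Hilbert's 17th Problem. We neither use nor prove this property. Acquistapace, Broglia and Shiota~\cite{ABS} showed in all dimensions that an open global semianalytic set can be described by strict inequalities. Their \L ojasiewicz inequality, which holds away from an analytic subset of smaller dimension, suggested the descent in Section~\ref{sec:glue}. Acquistapace, Broglia and Fernando~\cite{ABF16} obtained stability under closures and components for the larger class of locally finite unions of global semianalytic sets. The bounds for spaces of orderings which we quote are Br\"ocker's, and the induction in Proposition~\ref{prop:sep} is modeled on the pasting arguments of his theory \cite[Chapter~V]{ABR}.

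\subsection*{Notational conventions}
Rings are commutative and contain $\Q$. Manifolds are Hausdorff and second countable, but need not be connected. We write $\abs{\,\cdot\,}$ for the euclidean norm. A subset $U$ of a set $X$ is \emph{described in $X$ by} real functions $g_1,\dots,g_t$ if $U$ consists of the points at which the vector of signs of the $g_i$ lies in some set $\Sigma\subseteq\{-1,0,1\}^t$; we call $\Sigma$ the \emph{rule}. A \emph{lattice function of size $t$} over a ring $B$ is an expression
$$\varphi=\max_{1\leq i\leq t}\ \min_{1\leq l\leq t}\ g_{il}\qquad(g_{il}\in B),$$
with \emph{entries} $g_{il}$. The size can be increased by repeating entries, and is unaffected by multiplication with a square. The sum of lattice functions of sizes $t$ and $t'$ is a lattice function of size $tt'$.

\section{Valuation-Theoretic Preliminaries}\label{sec:val}

\noindent
We refer to \cite{BCR,ABR} for real spectra. A point $\alpha\in\Sper B$ is a morphism $g\mapsto g(\alpha)$ from $B$ to a real closed field $R_\alpha$ algebraic over the fraction field of its image; its kernel is the \emph{support} of $\alpha$. We always give $\Sper B$ the \emph{constructible} topology, in which it is compact and Hausdorff. For an ordering $\alpha$ of a field, $\cO_\alpha$ is the convex hull of $\Q$, and $\Gamma_\alpha$ is the value group of this valuation ring. For an abelian group $\Gamma$ we let $\rk\Gamma$ be the dimension of $\Gamma/2\Gamma$ over $\Z/2\Z$, and $\rr\Gamma$ its rational rank.

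\begin{lemma}\label{lem:groups}
If $\Gamma_0\subseteq\Gamma$ are torsion-free, then $\rk\Gamma\leq\rk\Gamma_0+\rr(\Gamma/\Gamma_0)$.
\end{lemma}
\begin{proof}
Elements independent modulo $2\Gamma$ are independent modulo $2\Gamma_1$ for each subgroup $\Gamma_1$ containing them. So we may assume that $\Gamma/\Gamma_0$ is finitely generated. Then $\Gamma$ has a subgroup $\Gamma_0\oplus\Z^e$ of finite index, where $e=\rr(\Gamma/\Gamma_0)$. By the Snake Lemma for multiplication by $2$, this subgroup has the same $\rk$ as $\Gamma$.
\end{proof}

\subsection{Orderings with small value groups}
Let $T$ be a preordering of a field $F$ and $X_T$ the space of orderings containing $T$. Fans enter only through the following two theorems; see \cite[Chapter~IV, \S7]{ABR} for (1) and \cite[Chapter~VI, \S1]{ABR} for~(2).

\begin{theorem}[Br\"ocker]\label{thm:Br}\mbox{}
\begin{enumerate}
\item Suppose $s\geq1$ and each finite fan in $X_T$ has at most $2^s$ elements. Then each constructible subset of $X_T$ is a union of sets $\{g_1>0,\dots,g_s>0\}$, $g_i\in F^\times$, whose number is bounded in terms of $s$ alone.
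\item For each fan of $F$ there is a valuation ring of $F$ which is convex for all orderings in the fan, and on whose residue field the fan induces at most two orderings.
\end{enumerate}
\end{theorem}

\noindent
The sets of orderings we shall meet are closed, but are not known in advance to have the form $X_T$. The next observation deals with this.

\begin{prop}\label{prop:field}
There is a non-decreasing function $\tau$ with the following property. Let $\Omega\subseteq\Sper F$ be closed, with $\rk\Gamma_\alpha\leq s$ for all $\alpha\in\Omega$, and let $C\subseteq\Sper F$ be constructible. Then some lattice function of size $\tau(s)$ over $F$ is positive on $\Omega\cap C$ and negative on $\Omega\setminus C$.
\end{prop}
\begin{proof}
Assume $\Omega\neq\emptyset$ and let $T$ consist of the elements which are non-negative on $\Omega$. We claim that for each $\beta\in X_T$ there is $\alpha\in\Omega$ with $\cO_\alpha=\cO_\beta$. Suppose not. For each $\alpha\in\Omega$ there is then $b\in F$ with $\abs{b(\beta)}<1/2$ and $\abs{b(\alpha)}>1$: take $b=c/q$ if $c\in\cO_\beta\setminus\cO_\alpha$, and $b=q/c$ if $c\in\cO_\alpha\setminus\cO_\beta$, with $q$ a large integer. By compactness, finitely many such elements $b_1,\dots,b_l$ serve all $\alpha\in\Omega$. Then $b_1^{2l}+\cdots+b_l^{2l}-1$ lies in $T$ and is negative at $\beta$, a contradiction.

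Given a fan in $X_T$, take a valuation as in Theorem~\ref{thm:Br}(2). Its value group $\Gamma$ is a quotient of $\Gamma_\beta$ for $\beta$ in the fan, so $\rk\Gamma\leq s$ by the claim. By the Baer--Krull Theorem the fan has at most $2^{s+1}$ elements. Now apply Theorem~\ref{thm:Br}(1) to $C\cap X_T$.
\end{proof}

\subsection{Separation over a local ring}\label{sec:local}
{\it In this subsection $R$ is a noetherian local ring of dimension at most $r$, with maximal ideal $\fm=(w_1,\dots,w_e)$ and residue field $\kappa$, and $B$ is an $R$-algebra which is finite as an $R$-module. We fix a closed set $\Omega\subseteq\Sper\kappa$ and put $\omega:=w_1^2+\cdots+w_e^2$.}

Let $\Sigma(B,\Omega)$ be the set of all $\alpha\in\Sper B$ with $\omega(\alpha)>0$ for which there is $\beta\in\Omega$ such that each unit of $R$ has the same sign at $\alpha$ as its residue class has at $\beta$. This set is compact, being the projection of a closed subset of $\Sper B\times\Omega$. Let $\alpha$ be one of its points. Elements of $\fm$ are infinitesimal at $\alpha$. For $b\in B$ the element $b\omega$ satisfies a monic equation whose other coefficients lie in $\fm$, so
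\begin{equation}\label{eq:bound}
\abs{b(\alpha)}<\omega(\alpha)^{-1}.
\end{equation}
Consider the convex valuation ring
$$V_\alpha:=\{c\in R_\alpha:\abs{c}\leq\omega(\alpha)^{-m}\text{ for some }m\geq1\}.$$
Composing $\alpha$ with the residue morphism of $V_\alpha$ gives a point $\alpha^\flat\in\Sigma(B,\Omega)$. A lattice function $\varphi$ is positive at $\alpha^\flat$ if and only if $\varphi(\alpha)>\omega(\alpha)^m$ for some $m$. Call $C\subseteq\Sigma(B,\Omega)$ \emph{stable} if $\alpha\in C$ implies $\alpha^\flat\in C$. Subsets defined by weak inequalities between lattice functions are stable. Compactness gives:

\begin{lemma}\label{lem:margin}
If a lattice function $\varphi$ is positive on a closed stable set $C$, then $\varphi\geq\omega^m$ on $C$ for some $m$. Likewise, if $\varphi$ is negative on $C$, then $-\varphi\geq\omega^m$ on $C$ for some $m$.
\end{lemma}

\noindent
{\it In the rest of this subsection we assume that $\rk\Gamma_\beta\leq s$ for all $\beta\in\Omega$.}

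\begin{lemma}\label{lem:rank}
Let $\alpha\in\Sigma(B,\Omega)$ have support $\fr$, and view $\alpha$ as an ordering of $F=\Frac(B/\fr)$. Then $\rk\Gamma_\alpha\leq s+r$.
\end{lemma}
\begin{proof}
Let $R'$ be the image of $R$ in $F$. Its convex hull in $F$ is a valuation ring dominating $R'$; let $\Gamma$ be its value group and $K$ its residue field. As $F$ is finite over $\Frac R'$, Abhyankar's inequality~\cite{Abh} gives $\rr\Gamma+\trdeg_\kappa K\leq r$. The ordering $\gamma$ induced on $K$ extends some $\beta\in\Omega$, and $\rr(\Gamma_\gamma/\Gamma_\beta)\leq\trdeg_\kappa K$. The exact sequence $0\to\Gamma_\gamma\to\Gamma_\alpha\to\Gamma\to0$ and Lemma~\ref{lem:groups} now yield
$$\rk\Gamma_\alpha\leq\rk\Gamma_\gamma+\rk\Gamma\leq s+\trdeg_\kappa K+\rr\Gamma\leq s+r.\qedhere$$
\end{proof}

\begin{prop}\label{prop:sep}
Let $C_+$, $C_-$ be disjoint stable sets, each the intersection of $\Sigma(B,\Omega)$ with a constructible set. Then there are a lattice function $\varphi$ over $B$ of size $\tau(s+r)^r$ and an integer $m$ such that $\pm\varphi\geq\omega^m$ on $C_\pm$.
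\end{prop}
\begin{proof}
Put $\tau:=\tau(s+r)$. For an ideal $I$ of $B$ let $C_\pm(I)$ be the set of points of $C_\pm$ whose support contains $I$; it is closed and stable. We show by induction on $d$: if $\dim B/I\leq d$, then there is $\varphi$ of size $\tau^d$ with $\pm\varphi>0$ on $C_\pm(I)$. The case $I=0$, $d=r$ and Lemma~\ref{lem:margin} then finish the proof. If $d=0$, then $\omega$ lies in every prime containing $I$, so $C_\pm(I)=\emptyset$.

Let $d>0$, and let $\fr_1,\dots,\fr_q$ be the minimal primes of $I$. The points of $\Sigma(B,\Omega)$ with support $\fr_i$ form a closed set of orderings of $\Frac(B/\fr_i)$. By Lemma~\ref{lem:rank} and Proposition~\ref{prop:field}, some lattice function of size $\tau$ over this field has sign $\pm$ at those points which lie in $C_\pm$. Clear denominators by a square, lift the entries to $B$, multiply them by the square of an element of $\bigcap_{j\neq i}\fr_j\setminus\fr_i$, and add the corresponding entries over $i$. This gives $\varphi_1$ of size $\tau$ over $B$ which has sign $\pm$ at all points of $C_\pm$ with support among the $\fr_i$.

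The set of points of $C_\pm(I)$ at which $\pm\varphi_1\leq0$ is compact. By prime avoidance each of its points is a zero of an element outside $\bigcup_i\fr_i$. Taking a finite product we get $b\notin\bigcup_i\fr_i$ such that $\pm\varphi_1>0$ on $C_\pm(I)\cap\{b\neq0\}$. The inductive hypothesis gives $\varphi_2$ of size $\tau^{d-1}$ for the ideal $I+(b)$. On the closed stable set $C_\pm(I)\cap\{\pm\varphi_2\leq0\}$ we have $b\neq0$, hence $\pm b^2\varphi_1\geq\omega^m$ for some $m$, by Lemma~\ref{lem:margin}. On the rest of $C_\pm(I)$ we have $\pm b^2\varphi_1\geq0$ and $\pm\varphi_2>0$. By \eqref{eq:bound}, $\varphi:=b^2\varphi_1+\omega^{m+2}\varphi_2$ is as required.
\end{proof}

\section{Global Analytic Functions and Horns}\label{sec:an}

\noindent
{\it From now on $A$ is the ring of analytic functions $\R^N\to\R$, and $\cO$ is the sheaf of real analytic functions on $\R^N$.} We write $\Ze(\,\cdot\,)$ for zero sets in $\R^N$. For functions on a subset of $\R^N$, the notation $\varphi\lesssim\psi$ means that $\varphi\leq C\psi$ for some continuous $C\colon\R^N\to\R^{>}$.

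We use three classical facts. Continuous functions on $\R^N$ can be approximated by elements of $A$ within any positive continuous error (Whitney). Every coherent sheaf on $\R^N$ is generated by its global sections and has no higher cohomology (Cartan~\cite{Cartan}). The ring of germs of analytic functions along a compact cube is noetherian (Frisch~\cite{Frisch}). By the last fact, $I\cO$ is coherent for every ideal $I$ of $A$.

\subsection{Fixed primes}
Let $A_x$ be the localization of $A$ at the ideal of functions vanishing at $x\in\R^N$. Sheaves of relations are generated by global sections, so $A_x\to\cO_x$ is faithfully flat. Hence $A_x$ is a regular local ring of dimension $N$. With Frisch's theorem it also follows that the localization of $A$ at the functions without zeros on a given compact cube is noetherian.

A prime ideal $\fp$ of $A$ is \emph{fixed} if $\Ze(\fp)\neq\emptyset$. In that case $A_\fp$ is a localization of some $A_x$, and $\fp$ is the set of global sections of $\fp\cO$. We put
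$$\kappa(\fp):=\Frac(A/\fp),\qquad\dim\fp:=N-\dim A_\fp.$$
Let $r=\dim A_\fp$. By the Jacobian criterion for $A_x$ \cite[\S30]{Mat}, there are generators $w_1,\dots,w_r\in\fp$ of $\fp A_\fp$ such that an $r\times r$ minor $\delta$ of their Jacobian matrix is not in $\fp$. The stalk of the coherent sheaf $((w)\cO:\fp\cO)$ at a point of $\Ze(\fp)$ is not contained in that of $\fp\cO$, so this sheaf has a global section outside $\fp$. Multiplying it by $\delta$ we get $\Delta_\fp\in A\setminus\fp$ with
\begin{equation}\label{eq:Delta}
\delta\mid\Delta_\fp,\qquad\Delta_\fp\cdot\fp\cO\subseteq(w_1,\dots,w_r)\cO.
\end{equation}
We fix these data for each $\fp$, with $\Delta_\fp=1$ if $\fp=0$. The set $\Ze(\fp)\setminus\Ze(\Delta_\fp)$ equals $\{w=0,\ \Delta_\fp\neq0\}$. It is a manifold of dimension $\dim\fp$, possibly empty.A family of ideals is \emph{locally finite} if the family of their zero sets is. Products and intersections of the corresponding sheaves are then coherent.

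\begin{lemma}\label{lem:dec}
Let $\cI$ be a coherent sheaf of ideals, with ideal of global sections $I$. There are a locally finite family of distinct fixed primes $\fp_j\supseteq I$ and integers $m_j\geq1$ such that $\prod_j\fp_j^{m_j}\cO\subseteq\cI$.
\end{lemma}
\begin{proof}
Let the $\fp_j$ be the fixed primes $\fp$ such that $\fp A_\fp$ is associated to $A_\fp/IA_\fp$. Those with a zero in a given compact cube are associated primes over a noetherian localization of $A$, so they are finite in number. By Artin--Rees we can choose $m_j$ such that $\fp_j^{m_j}(A_{\fp_j}/IA_{\fp_j})$ has no non-zero element killed by $\fp_j$. For each $x$, the image of $\prod_j\fp_j^{m_j}A_x$ in $A_x/IA_x$ then has no associated primes, so it is zero.
\end{proof}

\noindent
We call these $\fp_j$ the \emph{primes of $\cI$}; the union of their zero sets is $\Ze(\cI)$. If $\cI$ is a locally finite product, then each of its primes contains one of the factors. By Lemma~\ref{lem:dec} applied to $\fp+(\Delta_\fp)$ and induction, $\dim\Ze(\fp)\leq\dim\fp$.

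\begin{lemma}[Interpolation]\label{lem:CRT}
Let $(\fp_j)$ be a locally finite family of fixed primes, none contained in another, and let $M_j\geq1$. There are $e_j\in A\setminus\fp_j$, with $e_j\in\fp_i$ for $i\neq j$, such that for every family $(g_j)$ in $A$ some $g\in A$ satisfies $g\equiv e_j^2g_j\bmod\fp_j^{M_j}\cO$ for all $j$.
\end{lemma}
\begin{proof}
At a point of $\Ze(\fp_j)$, the stalk of $\prod_{i\neq j}\fp_i^{M_i}\cO$ is not contained in that of $\fp_j\cO$. So this sheaf has a global section $e_j\notin\fp_j$. Let $\cJ:=\bigcap_j\fp_j^{M_j}\cO$. The image of $e_j$ in $\cO/\cJ$ is supported in $\Ze(\fp_j)$. Hence $\sum_je_j^2g_j$ is a locally finite sum of sections of $\cO/\cJ$, and it lifts to some $g\in A$.
\end{proof}

\subsection{Gauges and horns}
A \emph{gauge} of a coherent sheaf of ideals $\cI$ is a function $\rho\in A$ which near each point lies between two positive constant multiples of the sum of the squares of local generators of $\cI$. Gauges exist. Indeed, $\cI$ extends to a conjugation-invariant Stein neighborhood of $\R^N$ in $\C^N$ \cite{Cartan}, where it is generated by countably many real sections $g_l$. If $\varepsilon_l>0$ decreases fast enough, then $\sum_l\varepsilon_lg_l^2$ converges there to a section of $\cI^2$, and its restriction is a gauge. A gauge remains one after multiplication by a positive element of $A$. If $\cI\subseteq\cJ$, then gauges satisfy $\rho_\cI\lesssim\rho_\cJ$, and a product of gauges is a gauge of the product.

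{\it In the rest of this section $\fp$ is a non-zero fixed prime, $\rho=\rho_\fp$ is a fixed gauge of $\fp\cO$, and $\kappa=\kappa(\fp)$. We let $w=(w_1,\dots,w_r)$, $\delta$ and $\Delta=\Delta_\fp$ be as above.}

\begin{definition}
A \emph{horn} is a set $\{x\in\R^N:\rho(x)<h(x)^2\}$, and a \emph{tube} is a set $\{(y,v)\in\Ze(\fp)\times\R^r:\abs{v}<\abs{h(y)}\}$, where $h\in A\setminus\fp$. A statement holds \emph{near $\fp$} if it holds on some horn, and \emph{on a thin tube} if it holds on some tube.
\end{definition}

\noindent
Using $h_1h_2/(1+h_1^2+h_2^2)$ one sees that the intersection of two horns contains a horn, and likewise for tubes. Let $u\in A\setminus\fp$, let $C$ be continuous and positive on $\R^N$, and let $\eta>0$. Taking for $h$ a high power of $u$ times a small positive analytic function gives
\begin{equation}\label{eq:small}
C\rho^\eta<\abs{u}\ \text{ near $\fp$},\qquad C(y)\abs{v}^\eta<\abs{u(y)}\ \text{ on a thin tube}.
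\end{equation}
We use this constantly. For example, \eqref{eq:Delta} gives $\Delta^2\rho\lesssim\abs{w}^2\lesssim\rho$, and so
\begin{equation}\label{eq:rho}
\rho^2\leq\abs{w}^2\leq\rho^{1/2}\quad\text{near $\fp$.}
\end{equation}
We also need the usual quantitative form of the Inverse Function Theorem.

\begin{lemma}\label{lem:Newton}
Let $G\colon\R^N\to\R^c$ be analytic, write $x=(x',x'')$ with $x''\in\R^c$, and let $\delta_G:=\det(\partial G/\partial x'')$. There is a continuous $\varepsilon\colon\R^N\to\R^>$ such that for each $x$ with $\eta:=\varepsilon(x)\abs{\delta_G(x)}\neq0$ the following hold. We have $\eta\leq 1$. On the ball $\{\tilde x:\tilde x'=x',\ \abs{\tilde x-x}<\eta\}$ the map $G$ is injective and $\abs{\delta_G}\geq\abs{\delta_G(x)}/2$. Each $b$ with $\abs{b-G(x)}<\eta^2$ has a preimage $\tilde x$ in this ball, and $\abs{\tilde x-x}\leq\abs{b-G(x)}/\eta$.
\end{lemma}
\begin{proof}
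Let $J=\partial G/\partial x''$. For a suitable continuous $C$ we have $\|J(x)^{-1}\|\leq C(x)/\abs{\delta_G(x)}$, and $J$, $\delta_G$ are $C(x)$-Lipschitz on the unit ball around $x$. If $\varepsilon(x)$ is small in terms of $C(x)$ and $\delta_G(x)$, then $\tilde x''\mapsto\tilde x''-J(x)^{-1}(G(\tilde x)-b)$ has Lipschitz constant at most $1/2$ on the ball in question. Apply the contraction principle.
\end{proof}

\noindent
Let $v=(v_1,\dots,v_r)$ also denote indeterminates. An element of $\kappa[v]$ defines a function on a thin tube, and an element of $A_\fp$ defines a function near $\fp$.

\begin{lemma}[Tubular coordinates]\label{lem:tube}
There are a continuous map $\sigma$ from a tube to $\R^N$, with $w(\sigma(y,v))=v$ and $\abs{\sigma(y,v)-y}\leq\abs{v}^{1/2}$, and a morphism $a\mapsto\widehat a\colon A_\fp\to\kappa[[v]]$, such that:
\begin{enumerate}
\item each horn contains the image under $\sigma$ of some tube; and given a tube $T$, each $x$ near $\fp$ equals $\sigma(y,w(x))$ for some $(y,w(x))\in T$;
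\item $\widehat a(0)$ is the residue class of $a$, and $A_\fp\to\kappa[[v]]/(v)^m$ is surjective for each $m$;
\item if $a\in A_\fp$, $m\geq1$, and $a^*\in\kappa[v]$ is congruent to $\widehat a$ modulo $(v)^m$, then $\abs{a\circ\sigma-a^*}\leq\abs{v}^{m-1/2}$ on a thin tube.
\end{enumerate}
\end{lemma}
\begin{proof}
Order the coordinates so that $\delta=\det(\partial w/\partial x'')$. On a thin tube, Lemma~\ref{lem:Newton} for $G=w$ at $y$ defines $\sigma(y,v)$ as the solution of $w=v$ near $y$ with the same $x'$. It is continuous, and the bound on $\sigma(y,v)-y$ follows from \eqref{eq:small}. Thus for $h\notin\fp$ we have $\abs{h(\sigma(y,v))}\geq\abs{h(y)}/2$ on a thin tube. Together with $\Delta^2\rho\lesssim\abs{w}^2$ this gives the first part of (1). For the second part let $x$ be near $\fp$. Lemma~\ref{lem:Newton} at $x$ gives $y$ with $y'=x'$, $w(y)=0$ and $\abs{y-x}\leq\abs{w(x)}^{1/2}$. For any given $h\notin\fp$ we have $\abs{h(y)}\geq\abs{h(x)}/2$ if $x$ lies in a small enough horn. Hence $\Delta(y)\neq0$, so $y\in\Ze(\fp)$, and $(y,w(x))\in T$. Injectivity in Lemma~\ref{lem:Newton} at $y$ gives $x=\sigma(y,w(x))$.

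Let $D_1,\dots,D_r$ be the vector fields with $D_ix'=0$ and $D_iw_j=\delta_{ij}$. They are commuting derivations of $A_\fp$. Let the coefficient of $v^\nu$ in $\widehat a$ be the residue class of $D^\nu a/\nu!$. Then $\widehat{w_i}=v_i$, and (2) follows. The functions $(D^\nu a)\circ\sigma$ are the $v$-derivatives of $a\circ\sigma$. Those of order $m$ are bounded on a thin tube by $C(y)/\abs{u(y)}$, for some continuous $C$ and $u\notin\fp$. Now (3) follows from Taylor's formula and \eqref{eq:small}.
\end{proof}

\subsection{Geometric orderings}
For any fixed prime $\fq$, let $\Omega(\fq)$ be the set of geometric orderings of $\kappa(\fq)$, as defined in the introduction. It is closed. Quantifier elimination for real closed fields gives:

\begin{lemma}\label{lem:QE}
Let $\theta\in A^p$, $u\in A\setminus\fq$ and $\beta\in\Omega(\fq)$. If a semialgebraic condition holds for $\theta(\beta)\in R_\beta^p$, then it holds for $\theta(y)$ at some $y\in\Ze(\fq)\setminus\Ze(u)$.
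\end{lemma}

\noindent
In the other direction, the sets $\Sigma(B,\Omega)$ control what happens on tubes and horns. A \emph{sign condition} is a finite boolean combination of inequalities.

\begin{lemma}[Transfer]\label{lem:transfer}\mbox{}
\begin{enumerate}
\item Let $B=R=\kappa[v]_{(v)}$ and $\omega=\abs{v}^2$. A sign condition on elements of $\kappa[v]$ which holds on $\Sigma(B,\Omega(\fp))$ holds at all points with $v\neq0$ of a thin tube.
\item Let $\fq\subseteq\fp$ be prime, $a_1,\dots,a_k\in A$, $R=(A/\fq)_\fp$, $\omega=\abs{w}^2$, and let $B=R[z_1,\dots,z_k]/(z_i^2-a_i)_i$. A sign condition on elements of $A[z]$ which holds on $\Sigma(B,\Omega(\fp))$ holds at all $(x,z)$ such that $x\in\Ze(\fq)$ is near $\fp$, $w(x)\neq0$, and $z_i^2=a_i(x)$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (2), suppose there are counterexamples over every horn. Choose an ultrafilter on the set of counterexamples which contains those over each horn. Taking signs along it gives a point $\alpha\in\Sper A[z]$ violating the condition. By \eqref{eq:small}, we have $\abs{a}<\abs{u}$ at $\alpha$ for all $a\in\fp$ and $u\in A\setminus\fp$. Hence $\alpha$ defines a point of $\Sper B$, and the signs of units of $R$ at $\alpha$ define an ordering $\beta$ of $\kappa$. Write $x=\sigma(y,w(x))$. For $u\notin\fp$, the values $u(x)$ and $u(y)$ have the same sign when $x$ is near $\fp$. So $\beta$ is geometric and $\alpha\in\Sigma(B,\Omega(\fp))$, a contradiction. The proof of (1) is the same, with tubes in place of horns.
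\end{proof}

\section{A Gluing Theorem}\label{sec:glue}

\noindent
{\it In this section $\fq$ is a fixed prime of dimension $n$, $f\in A\setminus\fq$, and $a_1,\dots,a_k\in A$ are divisors of $f$, where $k=0$ is allowed.} We put
$$X:=\{(x,z)\in\Ze(\fq)\times\R^k:\ f(x)\neq0,\ z_i^2=a_i(x)\text{ for }i=1,\dots,k\}.$$
As functions on $X$, elements of $A[z]$ can be taken to have degree at most one in each $z_i$, and we always do so. Let $U$ be open and closed in $X$, and let $\chi\colon X\to\{1,-1\}$ take the value $1$ exactly on $U$.

\begin{definition}
Let $\fp\supseteq\fq+(f)$ be a fixed prime. We say that $U$ is \emph{$t$-separated at $\fp$} if for each $m$ there are a lattice function $\varphi$ of size $t$ over $A[z]$ and an integer $m'$ such that
$$\chi\varphi\geq\rho_\fp^{m'}\quad\text{at all $(x,z)\in X$ with $x$ near $\fp$ and $f(x)^2\geq\rho_\fp(x)^m$.}$$
\end{definition}

\noindent
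Note that $\rho_\fp>0$ on $X$, since $f\in\fp$. The point of the definition is that $t$ is not allowed to depend on $\fp$ or $m$ in what follows, whereas $m'$ and the horn are.

\begin{prop}\label{prop:glue}
Suppose $U$ is $t$-separated at every fixed prime containing $\fq+(f)$. Then $U$ is described in $X$ by $n(t^2+1)+1$ elements of $A[z]$, with a rule depending only on $n$ and $t$.
\end{prop}
\begin{proof}
We construct $\rho_0,\dots,\rho_n\in A$ and lattice functions $\varphi_0,\dots,\varphi_{n-1}$ of size $t$ over $A[z]$ such that:
\begin{enumerate}
\item[(a)] $\rho_l$ is a gauge of a locally finite product of powers of fixed primes which contain $\fq+(f)$ and have dimension at most $n-1-l$;
\item[(b)] $\rho_0\leq f^2$ on $\Ze(\fq)$;
\item[(c)] for $l<n$ we have $\chi\varphi_l>0$ at all points of $X$ where $\rho_l\leq f^2$ and $\rho_l<\rho_{l+1}$.
\end{enumerate}
Apply Lemma~\ref{lem:dec} to $(\fq+(f))\cO$. A gauge of the resulting product is $\lesssim f^2$ on $\Ze(\fq)$, and after scaling it we get $\rho_0$.

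Suppose $l<n$ and $\rho_l$ is a gauge of $\prod_j\fp_j^{m_j}\cO$ as in (a), with distinct $\fp_j$. Write $\gamma_j:=\rho_{\fp_j}$, and let $J$ be the set of $j$ with $\dim\fp_j=n-1-l$. Let $j\in J$. No other $\fp_i$ is contained in $\fp_j$, so the product of the other factors has a global section $u\notin\fp_j$. Then $u^2\gamma_j^{m_j}\lesssim\rho_l$, hence $\rho_l\geq\gamma_j^{m_j+1}$ near $\fp_j$. The hypothesis now gives a lattice function $\psi_j$ of size $t$ and $m_j'$ such that
$$\chi\psi_j\geq\gamma_j^{m_j'}\quad\text{at all $(x,z)\in X$ with $x$ near $\fp_j$ and $\rho_l(x)\leq f(x)^2$.}$$
Apply Lemma~\ref{lem:CRT} to $(\fp_j)_{j\in J}$, with $M_j=2m_j'+2$, and to each coefficient of each entry of the $\psi_j$. This gives a single $\varphi_l$ of size $t$ such that
$$\abs{\varphi_l-e_j^2\psi_j}\lesssim\gamma_j^{m_j'+1}\quad\text{on $X$, for each $j\in J$;}$$
here we use that $\abs{z}$ is bounded on $X$ by a continuous function of $x$. By \eqref{eq:small} there is therefore a horn $H_j=\{\gamma_j<h_j^2\}$, $h_j\notin\fp_j$, such that $\chi\varphi_l>0$ at all points of $X$ over $H_j$ where $\rho_l\leq f^2$.

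Now consider the coherent sheaf
$$\cJ:=\prod_{j\in J}\big(\fp_j+(h_j)\big)^{m_j}\cO\cdot\prod_{j\notin J}\fp_j^{m_j}\cO.$$
Its primes contain $\fq+(f)$ and have dimension at most $n-2-l$. Let $\rho_{l+1}$ be a gauge of the product given by Lemma~\ref{lem:dec} for $\cJ$. On a given compact set all but finitely many factors are trivial, and there $\rho_{l+1}$ is at most a constant times the finite product
$$\prod_{j\in J}(\gamma_j+h_j^2)^{m_j}\prod_{j\notin J}\gamma_j^{m_j}.$$
Outside $H_j$ we have $\gamma_j+h_j^2\leq2\gamma_j$. Thus $\rho_{l+1}\lesssim\rho_l$ outside $\bigcup_{j\in J}H_j$, and after scaling we have $\rho_{l+1}\leq\rho_l$ there. This gives (c) and completes the construction.

The product in (a) is empty for $l=n$, so $\rho_n>0$ everywhere. Hence
$$K:=\{x\in\Ze(\fq):\ f(x)^2\geq\rho_n(x),\ a_1(x),\dots,a_k(x)\geq0\}$$
is closed in $\R^N$, and all $a_i$ are positive on $K$. Over $K$, Lagrange interpolation gives $\chi=\sum_{I\subseteq\{1,\dots,k\}}c_I(x)z^I$ with continuous $c_I\colon K\to\R$, where $z^I=\prod_{i\in I}z_i$. Extending the $c_I$ continuously and approximating them by analytic functions yields $\varphi_n\in A[z]$ with $\chi\varphi_n>0$ at all points of $X$ where $\rho_n\leq f^2$.

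Finally, given a point of $X$, let $l$ be the least index with $\rho_l<\rho_{l+1}$ there, and $l=n$ if there is none. Then $f^2\geq\rho_0\geq\cdots\geq\rho_l$, so the point lies in $U$ if and only if $\varphi_l>0$. Thus $U$ is described by the $n$ differences $\rho_{l+1}-\rho_l$, the $nt^2$ entries of $\varphi_0,\dots,\varphi_{n-1}$, and $\varphi_n$.
\end{proof}

\section{Value Groups of Geometric Orderings}\label{sec:groups}

\noindent
Define a non-decreasing sequence by $s(0):=0$ and
$$s(n):=n(t_n^2+1)+1,\quad\text{where }t_n:=\tau\big(s(n-1)+n\big)^n.$$
The following is Theorem~D.

\begin{theorem}\label{thm:groups}
If $\fq$ is a fixed prime of dimension $n$ and $\beta\in\Omega(\fq)$, then $\rk\Gamma_\beta\leq s(n)$.
\end{theorem}
\begin{proof}
We use induction on $n$. If $n=0$, then $\kappa(\fq)=\R$ and $\Gamma_\beta=0$. Let $n>0$, and suppose that the values of $a_1,\dots,a_k\in\kappa(\fq)^\times$ are independent modulo $2\Gamma_\beta$. Multiplying by squares and signs we arrange that the $a_i$ are given by elements of $A$ which are positive at $\beta$. Put $f:=a_1\cdots a_k$, let $X$ be as in Section~\ref{sec:glue}, and let
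$$U:=\{(x,z)\in X:z_1>0,\dots,z_k>0\}.$$
We show that $U$ has a description whose length does not depend on $k$.

Let $\fp\supseteq\fq+(f)$ be a fixed prime and let $m$ be given. Take $R$, $B$ and $\omega$ as in Lemma~\ref{lem:transfer}(2). Then $\dim R\leq n$, and by the inductive hypothesis the value groups of the orderings in $\Omega(\fp)$ have $\rk$ at most $s(n-1)$. Consider the subsets
$$C_+:=\{f^2\geq\omega^{2m},\ \min_iz_i\geq0\},\qquad C_-:=\{f^2\geq\omega^{2m},\ \min_iz_i\leq0\}$$
of $\Sigma(B,\Omega(\fp))$. They are stable, and they are disjoint since $z_i=0$ forces $f=0$. Proposition~\ref{prop:sep} gives a lattice function $\varphi$ of size $t_n$ over $B$ with $\pm\varphi\geq\omega^{m'}$ on $C_\pm$. After multiplying by the square of an element of $A\setminus\fp$ and increasing $m'$, using \eqref{eq:bound}, we can take its entries in $A[z]$. Lemma~\ref{lem:transfer}(2) and \eqref{eq:rho} show that $U$ is $t_n$-separated at $\fp$. By Proposition~\ref{prop:glue}, $U$ is described in $X$ by functions
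$$g_l=\sum_{I\subseteq\{1,\dots,k\}}c_{lI}z^I\qquad(c_{lI}\in A,\ l=1,\dots,s(n)).$$

For $\epsilon\in\{1,-1\}^k$ evaluate $g_l$ in $R_\beta$ at $z^\epsilon:=(\epsilon_1\sqrt{a_1},\dots,\epsilon_k\sqrt{a_k})$. By independence, the non-zero terms $c_{lI}z^I$ have pairwise distinct values under the natural valuation of $R_\beta$. So either $g_l(z^\epsilon)=0$ for all $\epsilon$, or one term dominates, and the sign of $g_l(z^\epsilon)$ is a constant times a character of the group $\{1,-1\}^k$. Suppose $k>s(n)$. These characters then have a non-trivial element $\epsilon$ in their common kernel, and each $g_l$ has the same sign at $z^\epsilon$ as at $z^{(1,\dots,1)}$. This, together with the positivity of the $a_i$, is a semialgebraic condition on the $a_i$ and $c_{lI}$. By Lemma~\ref{lem:QE} it holds at some $x\in\Ze(\fq)$. We obtain two points of $X$ over $x$, one in $U$ and one outside $U$, at which all $g_l$ have the same signs. This is impossible, so $k\leq s(n)$.
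\end{proof}

\section{Components on an Irreducible Set}\label{sec:comp}

\noindent
For a fixed prime $\fq$ and $f\in A\setminus\fq$ we write $\Ze(\fq)_f:=\Ze(\fq)\setminus\Ze(f)$. If $\Delta_\fq$ divides $f$, then this is a manifold, so its open and closed subsets are the unions of its components. {\it In this section we put $t:=\tau(s(N)+N)^N$.}

\begin{prop}\label{prop:comp}
Let $\fq$ be a fixed prime of dimension $n$, let $f\in A\setminus\fq$ be a multiple of $\Delta_\fq$, and let $U$ be open and closed in $\Ze(\fq)_f$. Then $U$ is described in $\Ze(\fq)_f$ by $n(t^2+1)+1$ elements of $A$, with a rule depending only on $n$ and $N$.
\end{prop}

\noindent
We prove this by induction on $n$. By Proposition~\ref{prop:glue} with $k=0$, it suffices to show that $U$ is $t$-separated at each fixed prime $\fp\supseteq\fq+(f)$. (For $n=0$ there are no such primes.) {\it For the rest of the section we fix such a $\fp$ and an integer $m\geq1$, and use the notation $\rho$, $\kappa$, $w$, $\sigma$ of Section~\ref{sec:an} for $\fp$.} Since $\dim\fp<n$, the proposition holds for $\fp$.

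\subsection{A polynomial model}
Let $F=(F_1,\dots,F_{N-n})$ be the chosen generators of $\fq A_\fq$, and $\delta_F$ their chosen Jacobian minor. Thus $\delta_F$ divides $f$, and $\Ze(\fq)_f=\{F=0,\ f\neq0\}$. Put $q:=2m$ and $L:=2q+6$. Let $f^*$ and $F^*$ be the truncations of $\widehat f$ and $\widehat F$ to degree at most $L+1$. On a thin tube they differ from $f\circ\sigma$ and $F\circ\sigma$ by at most $\abs{v}^{L+1}$. For a tube $T$, given by some $h\in A\setminus\fp$, we consider
$$W:=\big\{(y,v)\in T:\ v\neq0,\ \abs{f^*(y,v)}\geq\abs{v}^{q+1},\ \abs{F^*(y,v)}\leq\abs{v}^L\big\}.$$

\begin{lemma}\label{lem:retract}
If $T$ is thin enough, then there is a continuous map $\pi\colon W\to\Ze(\fq)_f$ such that $\pi(y,v)=\sigma(y,v)$ whenever $F(\sigma(y,v))=0$.
\end{lemma}
\begin{proof}
Let $(y,v)\in W$ and $x_0:=\sigma(y,v)$. Then $\abs{f(x_0)}\geq\abs{v}^{q+1}/2$ and $\abs{F(x_0)}\leq2\abs{v}^L$. If $\fq=0$, put $\pi:=\sigma$. Otherwise let $\varepsilon$ be as in Lemma~\ref{lem:Newton} for $G=F$. As $\delta_F$ divides $f$, \eqref{eq:small} gives $\eta:=\varepsilon(x_0)\abs{\delta_F(x_0)}\geq\abs{v}^{q+2}$ for thin $T$. So $\abs{F(x_0)}<\eta^2$, and the lemma provides a zero $x$ of $F$ with $\abs{x-x_0}\leq2\abs{v}^{q+4}$. It is the only zero in the ball considered there, so it depends continuously on $x_0$, and it equals $x_0$ if $F(x_0)=0$. For thin $T$ we have $\abs{f(x)-f(x_0)}\leq\abs{v}^{q+3}<\abs{f(x_0)}$. Hence $f(x)\neq0$, and we put $\pi(y,v):=x$.
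\end{proof}

\noindent
Fix such a $T$, and let $W_+:=\pi^{-1}(U)$ and $W_-:=W\setminus W_+$. Both sets are open and closed in $W$.

\begin{lemma}\label{lem:cells}
There are $u\in A\setminus\fp$, $\theta\in A^p$ and semialgebraic sets $D_\pm\subseteq\R^p\times\R^r$ such that for all $y\in\Ze(\fp)_u$ and $v\in\R^r$,
$$(y,v)\in W_\pm\quad\Longleftrightarrow\quad(\theta(y),v)\in D_\pm.$$
\end{lemma}
\begin{proof}
Let $\theta$ list $h$ and numerators and denominators of the coefficients of $f^*$ and $F^*$. Where the denominators do not vanish, $W$ is defined by $(\theta(y),v)\in D$ for a semialgebraic set $D$. Take a cylindrical decomposition adapted to $D$ \cite[\S2.3]{BCR}. So $D$ is a finite union of cells $E$, each homeomorphic over its projection $E'\subseteq\R^p$ to some $E'\times(0,1)^j$. Choose finitely many polynomials $P$ describing all the sets $E'$. Let $u$ be the product of $\Delta_\fp$, the denominators, and those $P(\theta)$ which are not in $\fp$.

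All $P(\theta)$ have locally constant sign on $\Ze(\fp)_u$. Hence $Y_E:=\{y\in\Ze(\fp)_u:\theta(y)\in E'\}$ is open and closed in $\Ze(\fp)_u$. The set of $(y,v)$ with $y\in\Ze(\fp)_u$ and $(\theta(y),v)\in E$ is homeomorphic over $Y_E$ to $Y_E\times(0,1)^j$. Its intersection with $W_+$ is open and closed in it, so is the part lying over an open and closed subset of $Y_E$. By Proposition~\ref{prop:comp} for $\fp$, this subset is described in $\Ze(\fp)_u$ by finitely many elements of $A$. Adding these to $\theta$, for all $E$, gives the lemma.
\end{proof}

\subsection{Separation in the model}
The length of $\theta$ is not under control. We now remove this defect. Let $B=R=\kappa[v]_{(v)}$ and $\omega=\abs{v}^2$, and put
$$C_\pm:=\big\{\alpha\in\Sigma(B,\Omega(\fp)):(\theta(\alpha),v(\alpha))\in D_\pm\big\},$$
where $\theta$ is viewed in $\kappa^p$, and $D_\pm$ is extended to $R_\alpha$.

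\begin{lemma}\label{lem:stable}
The sets $C_+$ and $C_-$ are disjoint and stable.
\end{lemma}
\begin{proof}
For each $y\in\Ze(\fp)_u$, the fibers of $D_+$ and $D_-$ over $\theta(y)$ are disjoint relatively closed subsets of the punctured ball $0<\abs{v}<\abs{h(y)}$. This is a semialgebraic condition on $\theta(y)$. By Lemma~\ref{lem:QE}, applied to its negation, it also holds for $\theta(\beta)$ over $R_\beta$, for each $\beta\in\Omega(\fp)$.

Let $\alpha\in\Sigma(B,\Omega(\fp))$ induce $\beta$ on $\kappa$, so that $R_\beta\subseteq R_\alpha$. By the above, $\alpha$ does not lie in both $C_+$ and $C_-$. Suppose $\alpha\in C_\pm$. By the Finiteness Theorem \cite[\S2.7]{BCR}, the fiber of $D_\pm$ over $\theta(\beta)$ is the intersection of the punctured ball with a finite union of sets defined by weak polynomial inequalities over $R_\beta$. By \eqref{eq:bound}, the valuation ring $V_\alpha$ contains $R_\beta$ and the $v_i(\alpha)$. So $v(\alpha^\flat)$ satisfies all weak inequalities over $R_\beta$ that $v(\alpha)$ does. It also lies in the punctured ball, since $\alpha^\flat\in\Sigma(B,\Omega(\fp))$. Hence $\alpha^\flat\in C_\pm$.
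\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:comp}]
By Theorem~\ref{thm:groups} we can apply Proposition~\ref{prop:sep} with $s=s(N)$ and with $N$ as the bound on the dimension. After clearing denominators by a square, we get a lattice function $\varphi^*$ of size $t$ over $\kappa[v]$ and $m'$ with $\pm\varphi^*\geq\omega^{m'}$ on $C_\pm$. By Lemmas~\ref{lem:transfer}(1) and~\ref{lem:cells},
$$\pm\varphi^*\geq\abs{v}^{2m'}\quad\text{at all points of $W_\pm$ in a thin tube.}$$
Lift the entries of $\varphi^*$ to $A_\fp$ modulo $(v)^{2m'+2}$, by Lemma~\ref{lem:tube}(2), and multiply by the square of a common denominator. Lemma~\ref{lem:tube}(3) and \eqref{eq:small} show that the resulting lattice function $\varphi$, of size $t$ over $A$, satisfies
$$\pm\varphi\circ\sigma\geq\abs{v}^{2m'+1}\quad\text{at all points of $W_\pm$ in a thin tube $T'\subseteq T$.}$$

Now let $x\in\Ze(\fq)_f$ be near $\fp$, with $f(x)^2\geq\rho(x)^m$. By Lemma~\ref{lem:tube}(1), $x=\sigma(y,v)$ with $(y,v)\in T'$ and $v=w(x)$. As $\rho(x)>0$, \eqref{eq:rho} gives $v\neq0$ and $\abs{f(x)}\geq\abs{v}^q$. Since also $F(x)=0$, it follows that $(y,v)\in W$ and $\pi(y,v)=x$. So $(y,v)$ lies in $W_+$ if $x\in U$, and in $W_-$ otherwise. Therefore
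$$\chi(x)\varphi(x)\geq\abs{w(x)}^{2m'+1}\geq\rho(x)^{2m'+1}.$$
Thus $U$ is $t$-separated at $\fp$.
\end{proof}

\section{The Structure of Global Semianalytic Sets}\label{sec:main}

\subsection{The criterion in $\R^N$}
Call $S\subseteq\R^N$ \emph{generically locally constant} if for each fixed prime $\fq$ there is $f\in A\setminus\fq$ such that $S\cap\Ze(\fq)_f$ is open and closed in $\Ze(\fq)_f$. We may always replace $f$ by $f\Delta_\fq$ here.

\begin{theorem}\label{thm:main}
A subset of $\R^N$ is global semianalytic if and only if it is generically locally constant. In that case it is described in $\R^N$ by elements of $A$ whose number is bounded in terms of $N$ alone.
\end{theorem}
\begin{proof}
If $S$ is described by $g_1,\dots,g_l$, take for $f$ the product of those $g_i$ which are not in $\fq$. Conversely, let $S$ be generically locally constant. We show by induction on $n=-1,\dots,N$: if all primes of a coherent sheaf of ideals $\cI$ have dimension at most $n$, then $S\cap\Ze(\cI)$ is described in $\Ze(\cI)$ by a number of functions bounded in terms of $n$ and $N$. The case $\cI=0$ is the theorem. For $n=-1$ we have $\Ze(\cI)=\emptyset$.

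Let $n\geq0$, let $\fq_j$ be the primes of $\cI$, and let $J$ be the set of $j$ with $\dim\fq_j=n$. For $j\in J$, Proposition~\ref{prop:comp} gives $f_j\notin\fq_j$ and functions $g_{j1},\dots,g_{jl}$ describing $S$ in $\Ze(\fq_j)_{f_j}$, where $l$ and the rule do not depend on $j$. Lemma~\ref{lem:CRT} gives $e_j\notin\fq_j$ and $g_1,\dots,g_l\in A$ with $g_i\equiv e_j^2g_{ji}\bmod\fq_j$ for all $j\in J$. Put
$$\cI':=\prod_{j\in J}\big(\fq_j+(e_jf_j)\big)\cO\cdot\prod_{j\notin J}\fq_j\cO.$$
Each point of $\Ze(\cI)\setminus\Ze(\cI')$ lies in $\Ze(\fq_j)_{e_jf_j}$ for some $j\in J$. Hence $g_1,\dots,g_l$ describe $S$ in $\Ze(\cI)\setminus\Ze(\cI')$. The primes of $\cI'$ have dimension at most $n-1$, so the inductive hypothesis describes $S$ in $\Ze(\cI')$. A gauge of $\cI'$ distinguishes the two cases.
\end{proof}

\subsection{Manifolds}
{\it In this subsection $M$ is a real analytic manifold of dimension $n$.} By Grauert's theorem~\cite{Grauert} we may take $M$ to be a closed analytic submanifold of $\R^N$, with $N=2n+1$. Its sheaf of ideals is coherent. So $M$ is the zero set of a gauge, and $A\to\cO(M)$ is surjective. A subset of $M$ is therefore global semianalytic, or $C$-analytic, in $M$ if and only if it is so in $\R^N$. In particular, Theorem~B follows from Theorem~\ref{thm:main}. The next two corollaries make up Theorem~A.

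\begin{cor}
Every union $U$ of connected components of a global semianalytic set $S\subseteq M$ is global semianalytic.
\end{cor}
\begin{proof}
Given a fixed prime $\fq$, take a multiple $f\notin\fq$ of $\Delta_\fq$ such that $S\cap\Ze(\fq)_f$ is a union of components of the manifold $\Ze(\fq)_f$. Each of these is connected, so lies in a single component of $S$. Hence $U\cap\Ze(\fq)_f$ is also a union of components of $\Ze(\fq)_f$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{cor}
Every set $E\subseteq M$ which is determined by the local topology of a global semianalytic set $S\subseteq M$ is global semianalytic.
\end{cor}
\begin{proof}
Let $\fq$ be a fixed prime of dimension $d$, with its chosen functions $w_j$ and $\Delta_\fq$. Let $g_1,\dots,g_l\in A$ describe both $M$ and $S$ in $\R^N$. All these functions extend holomorphically to a conjugation-invariant open neighborhood $V$ of $\R^N$ in $\C^N$. By Whitney~\cite[\S19]{Whitney} there is a filtration $V=V_N\supseteq\cdots\supseteq V_0\supseteq V_{-1}=\emptyset$ by closed complex analytic subsets with the following properties: $V_i\setminus V_{i-1}$ is empty or a manifold of dimension $i$; these manifolds satisfy Whitney's conditions; and the complex zero set of each of our functions is a union of their components. The filtration is built by successively removing loci of bad points. Removing their conjugates as well, we arrange that each $V_i$ is invariant under conjugation.

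The sets $\Lambda_i:=(V_i\setminus V_{i-1})\cap\R^N$ then form a Whitney stratification of $\R^N$. Each $g_j$ has constant sign on each component of each $\Lambda_i$, so $M$ and $S$ are unions of such components. By the Thom--Mather theorem on local triviality along strata~\cite{Mather}, the topological type of the germ of $(\R^N,M,S)$ is locally constant on $\Lambda_i$. Hence $E\cap\Lambda_i$ is open and closed in $\Lambda_i$.

The complex set $\{w=0,\ \Delta_\fq\neq0\}$ is a manifold of dimension $d$ and a union of components of strata, so it lies in $V_d$. Let $\cI\subseteq\cO$ be the coherent sheaf of germs whose complexifications vanish on $V_{d-1}$. For $x\in\Ze(\fq)$ we have $\dim\cO_x/\cI_x<d=\dim\cO_x/\fq\cO_x$. So $\cI$ has a global section $u\notin\fq$. Then $\Ze(\fq)_{u\Delta_\fq}\subseteq\Lambda_d$. Thus $E$ is generically locally constant, and Theorem~\ref{thm:main} applies.
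\end{proof}

\noindent
It remains to restate Theorem~\ref{thm:main} without prime ideals.

\begin{proof}[Proof of Theorem C]
Suppose $S\subseteq M$ satisfies the condition in Theorem~C, and let $\fq$ be a fixed prime. If $\Ze(\fq)\not\subseteq M$, take $f\notin\fq$ vanishing on $M$; then $S\cap\Ze(\fq)_f=\emptyset$. If $\Ze(\fq)\subseteq M$, then the boundary of $S\cap\Ze(\fq)$ in $\Ze(\fq)$ lies in a set $\Ze(f)$ of dimension less than $\dim\Ze(\fq)$. So $f\notin\fq$, and $S\cap\Ze(\fq)_f$ is open and closed in $\Ze(\fq)_f$. By Theorem~\ref{thm:main}, $S$ is global semianalytic.

Conversely, let $S$ be global semianalytic and $X\subseteq M$ be $C$-analytic and non-empty. Let $I\subseteq A$ be the ideal of functions vanishing on $X$, and let $\fq_j$ be the minimal ones among the primes of $I\cO$. Then $X=\bigcup_j\Ze(\fq_j)$. Lemma~\ref{lem:CRT} gives $e_j\notin\fq_j$ vanishing on $\Ze(\fq_i)$ for $i\neq j$. Since $e_j\Delta_{\fq_j}\notin I$, the manifold $\Ze(\fq_j)\setminus\Ze(\Delta_{\fq_j})$ is non-empty, so $\dim\fq_j\leq\dim X$. Choose $f_j\notin\fq_j$ such that $S\cap\Ze(\fq_j)_{f_j}$ is open and closed in $\Ze(\fq_j)_{f_j}$. The sets $\Ze(\fq_j)_{e_jf_j}$ are open in $X$. Hence the boundary of $S\cap X$ in $X$ lies in the zero set of $\prod_j(\fq_j+(e_jf_j))\cO$. This is a $C$-analytic subset of $M$ of dimension less than $\dim X$.
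\end{proof}

\end{document}
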